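\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Os}{\mathscr{O}}
\newcommand{\Is}{\mathscr{I}}
\newcommand{\Nv}{\mathcal{N}^{\vee}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cone}{\operatorname{Cone}}

\title{Higher normality via derived self-intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

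\begin{document}

\begin{abstract}
We prove that a submanifold of complex projective space of codimension $c$ and dimension at least $2c(c+1)k+c$ is $k$-normal, and that its ideal is generated by a regular sequence in degrees at most $k$. Nothing is assumed about its degree. In codimension two, we use the Atiyah class to prove the vanishing conjectured by Peskine and Van de Ven, in twice the predicted range.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Hartshorne}, Hartshorne conjectured that a submanifold $X\subset\PP^N$ of dimension $n$ and codimension $c$ is a complete intersection if $n>2c$. This is open even for $c=2$ and $n$ arbitrarily large (see \cite{BV}). The conjecture implies that $X$ is \emph{$k$-normal} for every $k$, i.e., that every section of $\Os_X(k)$ is the restriction of a polynomial. Zak proved this for $k=1$ (\cite{Zak}). For general $k$ there is a conjecture, attributed to Peskine and Van de Ven and also to Zak (see \cite{Schneider}), which says that
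\begin{equation}\label{eq:PV}
H^j(\PP^N,\Is_X(k))=0 \qquad\text{for } j\ge 1,\quad k\ge0,\quad (j+k)(c-1)<n.
\end{equation}
In codimension two, quadratic normality in high dimension is due to Peternell, Le Potier and Schneider (\cite{PLS}) and to Ein (\cite{Ein}). Ran obtained $k$-normality under a bound on $n$ which is quadratic in $k$ (\cite{Ran2}), and Alzati and Ottaviani proved the vanishing in \eqref{eq:PV} for $N\ge j+4k+3$ (\cite{AO1}, \cite{AO2}). In higher codimension, Brandigi extended Ran's theorem under the assumption that a $(k+1)$-secant line passes through a general point, and proved quadratic normality under the assumption that a certain Chern class is nonzero (\cite{Brandigi}). To our knowledge it was not known, for any $c\ge3$ and $k\ge2$, that large dimension alone forces $k$-normality.

In this paper, we show that it does for all $c$ and $k$, with a bound which is linear in $k$. Our main result, Theorem \ref{thm:main}, says that if
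\[ n\ge 2c(c+1)k+c, \]
then in degrees at most $k$ the ring $\bigoplus_t H^0(X,\Os_X(t))$ is the quotient of the polynomial ring by a regular sequence of at most $c$ forms, whose differentials are independent at every point of $X$. So in this range of degrees $X$ has the section ring predicted by Hartshorne's conjecture, whatever the degree of $X$ is. In codimension two we prove \eqref{eq:PV} in full. In fact Theorem \ref{thm:codim2} gives, for $N\ge6$,
\[ H^j(\PP^N,\Is_X(k))=0\qquad\text{for } j\ge1,\quad k\ge0,\quad j+\lfloor k/2\rfloor<n. \]
For example, every smooth fourfold in $\PP^6$ is $5$-normal.

Our starting point is the derived self-intersection $\Os_X\otimes^L_{\Os_Y}\Os_X$ of a closed embedding $X\hookrightarrow Y$. Its cohomology sheaves are the exterior powers of the conormal bundle $\Nv$, and Arinkin and C\u{a}ld\u{a}raru determined when it is their direct sum (\cite{AC}). For embeddings with a split normal sequence, Yu studied it through Koszul-type resolutions over a Dolbeault dga, and related it to the problem of writing $X$ as a zero locus in its second-order neighborhood (\cite{Yu}). In $\PP^N$ only linear subspaces have a split normal sequence, but the Hochschild--Kostant--Rosenberg (HKR) filtration always exists. We show that in low degrees it extends across the vertex of the affine cone over $X$. The identity $\wedge^{c+1}\Nv=0$ then holds at the vertex, where it says that the minimal model of the Dolbeault dga of the cone has no even generator of low degree. A section of $\Os_X(k)$ which is not a polynomial would produce such a generator.

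Several of the ingredients are classical. The filtration is Quillen's (\cite{Quillen}), and the use of Sullivan's minimal models in commutative algebra follows Avramov and Halperin (\cite{AH}). The idea of playing vanishing theorems for the normal bundle against its top Chern class goes back to Faltings (\cite{Faltings}), and it is used in several of the papers cited above. The version in \S\,\ref{sec:atiyah} comes from the Cayley--Hamilton identity for the Atiyah class.

We do not prove Hartshorne's conjecture, nor all of \eqref{eq:PV} when $c\ge3$. For $j=1$ our bound exceeds the conjectured one by a factor of order $c$. For $j\ge2$ we need a numerical hypothesis on the Chern classes of $X$. Under it, Theorem \ref{thm:roots} gives vanishing for $j+k\le n+1-2^c$, which goes beyond \eqref{eq:PV} when $n$ is large.

The sections are arranged as follows. In \S\,\ref{subsec:vanishing} and \S\,\ref{subsec:modules}, we collect the vanishing theorems and the facts about graded modules that we need. In \S\,\ref{subsec:model}, we construct the minimal model of the cone. In \S\,\ref{sec:HKR}, we compare its cotangent complex with the conormal bundle. The main theorem is proved in \S\,\ref{sec:main}. The last section treats codimension two and the higher cohomology of $\Is_X$, and it uses only \S\,\ref{subsec:vanishing}.

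\section{Preliminaries}

Throughout, $X\subset\PP=\PP^N$ is a connected closed complex submanifold of dimension $n$ and codimension $c\ge2$, with normal bundle $\mathcal N$. We write $S=\CC[x_0,\dots,x_N]$, $V=S_1$, and $I\subset S$ for the ideal of $X$. The hyperplane class in $H^1(\Omega^1)$ is denoted by $h$. In \S\S\,\ref{subsec:model}--\ref{sec:main} we assume $n\ge3c$.

\subsection{Vanishing theorems}\label{subsec:vanishing}

By Barth's theorem (\cite{Barth1}), the restriction map $H^i(\PP,\CC)\to H^i(X,\CC)$ is bijective for $i\le n-c$. Hence
\begin{equation}\label{eq:barth}
H^j(X,\Os_X)=0\quad\text{for } 0<j\le n-c .
\end{equation}
If $n\ge3c$, it also gives $H^b(X,\Omega^b_X)=\CC h^b$ for $b\le c$.

We use the Le Potier--Sommese vanishing theorem in the following form (Prop.~1.7, \cite{EL}). If $E_1,\dots,E_m$ are globally generated bundles of ranks $e_1,\dots,e_m$ on $X$ and $\mathcal A$ is an ample line bundle, then
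\[ H^i(X,\omega_X\otimes\wedge^{a_1}E_1\otimes\cdots\otimes\wedge^{a_m}E_m\otimes\mathcal A)=0\quad\text{for } i>\textstyle\sum_l(e_l-a_l). \]
Since $\mathcal N(-1)$ is globally generated, Serre duality gives the next statement. The case $m=0$ is Kodaira's theorem.

\begin{proposition}\label{prop:LP}
Let $F=\wedge^{a_1}\Nv[a_1]\otimes\cdots\otimes\wedge^{a_m}\Nv[a_m]$, where $m\ge0$ and $1\le a_l\le c$. Then $H^j(X,F(t))=0$ for $t<a_1+\dots+a_m$ and $j<n-mc$.
\end{proposition}

\subsection{Graded modules}\label{subsec:modules}

All our complexes have a cohomological \emph{degree} $j$, written as a superscript, and a \emph{weight} $t$, written as a subscript. Differentials preserve the weight, and signs depend only on the degree. The variables $x_i$ have degree $0$ and weight $1$. As usual, $M(-i)_t=M_{t-i}$.

A complex $M$ of graded $S$-modules defines a complex of sheaves $\widetilde M$ on $\PP$. Let $LM$ be the total complex of the \v{C}ech complex $\bigoplus M_{x_i}\to\bigoplus M_{x_ix_l}\to\cdots$, so that
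\[ H^j(LM)_t=H^j(\PP,\widetilde M(t)). \]
We set $C(M)=\Cone(M\to LM)$. The functors $L$ and $C$ are exact.

We call $M$ \emph{finite} if its total cohomology is finitely generated over $S$. It is then quasi-isomorphic to a bounded minimal complex $P$ of finitely generated free modules. We write $\pd M\le e$ if $P$ lies in degrees $\ge-e$. This invariant is subadditive under $\otimes^L_S$.

\begin{lemma}[Auslander--Buchsbaum]\label{lemma:AB}
A finite complex $M$ satisfies $\pd M\le e$ if and only if $H^j(C(M))=0$ for all $j<N-e$.
\end{lemma}

\begin{proof}
We have $C(P)\simeq H\otimes_SP[-N]$ with $H=\bigoplus_tH^N(\PP,\Os(t))$. By minimality, the socle of $H$ tensored with the lowest nonzero term of $P$ survives in cohomology.
\end{proof}

\subsection{Minimal model of the cone}\label{subsec:model}

Consider the Dolbeault dga
\[ A=\CC\oplus\bigoplus_{t\ge1}\mathcal A^{0,\bullet}(X,\Os_X(t)). \]
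It is a graded commutative dga over $S$. By Serre's theorems, the map $S/I\to A$ is a quasi-isomorphism in large weights. So $A$ is finite over $S$ and $\widetilde A\simeq\Os_X$.

We construct a free graded commutative dga $B=S[W]$ and a quasi-isomorphism $B\to A$ by induction on the weight. Suppose that $B_{<t}=S[W_1\oplus\dots\oplus W_{t-1}]$ and a map $B_{<t}\to A$ have been defined, and that this map is a quasi-isomorphism in weights $<t$. Set
\begin{equation}\label{eq:W}
W^j_t=H^j\bigl(\Cone(B_{<t}\to A)\bigr)_t .
\end{equation}
A choice of cocycles representing a basis of $W_t$ defines $d\colon W_t\to B_{<t}$ and a map $W_t\to A$, and the extended map is a quasi-isomorphism in weights $\le t$. The results of this section and the next hold for every such choice.

We have $W^j_t=0$ for $j<1-2t$. Indeed, by induction the weight $t$ part of $B_{<t}$ lies in degrees $\ge2-2t$.

\begin{definition}
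The \emph{total degree} of an element of degree $j$ and weight $t$ is $j+2ct$. The \emph{order} $\ord M$ of a complex $M$ is the infimum of the total degrees of its nonzero homogeneous cohomology classes.
\end{definition}

Since $c\ge2$, every homogeneous element of $B$ of positive weight has total degree at least $3$. Tensor products of dg $B$-modules will always be derived. We compute them with semi-free models.

\begin{lemma}\label{lemma:order}
If $M$ and $M'$ are dg $B$-modules whose weights and orders are bounded below, then
$\ord(M\otimes_BM')\ge\ord M+\ord M'$.
\end{lemma}

\begin{proof}
Construct a semi-free model $B\otimes Y\to M$ by induction on the weight, taking for $Y_t$ the cohomology of the cone of $(B\otimes Y_{<t})_t\to M_t$. If $Y_{<t}$ lies in total degrees $\ge\ord M$, then $(B\otimes Y_{<t})_t$ lies in total degrees $\ge\ord M+3$. Hence $Y_t$ also lies in total degrees $\ge\ord M$. Now $M\otimes_BM'$ has a filtration, finite in each weight, with quotients $Y_t\otimes M'$.
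\end{proof}

Let $J$ be the kernel of the multiplication $B\otimes_SB\to B$. Then $\LL=J/J^2=\Omega_{B/S}$ is the cotangent complex of $B$ over $S$. We write $\delta\colon B\to\LL$ for the universal derivation. The module $\LL$ is semi-free on $\delta W$, so $\ord\LL\ge3$, and $\LL\otimes_B\CC=W$ with zero differential. The ideal $J^p$ lies in weights $\ge p$, and the HKR filtration has quotients
\begin{equation}\label{eq:HKR}
J^p/J^{p+1}=\Sym^p_B\LL .
\end{equation}
Here and below, symmetric powers are taken in the graded sense.

\begin{lemma}\label{lemma:sheaf}
We have $\widetilde\LL\simeq\Nv[1]$. If $dw=f\in I$, then $\delta w$ corresponds to the class of $f$ in $\Nv$. The cohomology sheaves of $\widetilde J$ are $\wedge^a\Nv$ in degree $-a$, for $1\le a\le c$. For $p>c$ the complex $\widetilde{J^p}$ is acyclic.
\end{lemma}

\begin{proof}
Away from $X$ the dga $\widetilde B$ is acyclic, and so are all modules over it. Near a point of $X$, every local section $g$ of $\Is_X$ has the form $dw$, where $w$ is unique up to a boundary. So $g\mapsto\delta w$ defines a map $\Nv\to\mathcal H^{-1}(\widetilde\LL)$.

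Choosing such $w$ for local equations $g_1,\dots,g_c$ of $X$ gives a quasi-isomorphism from their Koszul algebra to $\widetilde B$. Both algebras are semi-free over $\Os_\PP$, hence cofibrant on an affine open set (\cite{Hinich}). Therefore we obtain quasi-isomorphisms on the K\"ahler differentials, on their symmetric powers and on $J$. By \eqref{eq:HKR} the same holds for each $J^p$. For the Koszul algebra all the assertions are clear.
\end{proof}

By \eqref{eq:barth} and Kodaira's theorem, $C(B)$ has no cohomology in degrees $\le n-c$. Put $\overline B=B/S$, and note that $J\cong B\otimes_S\overline B$ as a complex of $S$-modules. Lemma \ref{lemma:AB} gives
\begin{equation}\label{eq:pdB}
\pd B\le2c-1,\qquad \pd\overline B\le2c-1,\qquad \pd J\le4c-2 .
\end{equation}

\section{Cotangent complex of the cone}\label{sec:HKR}

In this section, we compare the tensor powers of $\LL$ with the cohomology of the tensor powers of $\Nv$. For $m\ge1$ let
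\[ \Gamma_m=\bigl(L(\LL^{\otimes_B m})\bigr)_{\ge m}. \]
This is a dg $B$-module, finite over $S$, with
\[ H^j(\Gamma_m)_t=H^{j+m}\bigl(X,(\Nv)^{\otimes m}(t)\bigr)\qquad\text{for } t\ge m. \]
In particular $\ord\Gamma_m\ge m(2c-1)\ge3$. The natural map $\LL^{\otimes m}\to\Gamma_m$ is a quasi-isomorphism on the associated sheaves. The cohomology of $C(\Gamma_m)$ is that of $L(\LL^{\otimes m})$ in weights $<m$, which lies in degrees $\ge n-mc$ by Proposition \ref{prop:LP}. Hence
\begin{equation}\label{eq:pdGamma}
\pd\Gamma_m\le(m+1)c .
\end{equation}

Let $m\ge2$. The module $\Gamma_1\otimes_B\Gamma_{m-1}$ lies in weights $\ge m$, and the map from $\LL^{\otimes m}$ to it becomes a quasi-isomorphism after applying $L$. So in the derived category we have a factorization
\[ \LL^{\otimes m}\longrightarrow\Gamma_1\otimes_B\Gamma_{m-1}\xrightarrow{\ \mu_m\ }\Gamma_m . \]

\begin{proposition}\label{prop:kunneth}
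For $m\ge2$, the cone of $\mu_m$ has order at least $n$.
\end{proposition}

\begin{proof}
The cone lies in weights $\ge m$. Fix a weight $t\ge m$ and put $s=t-m$. Truncating the normalized bar resolution of $B$ over $S$ gives an exact sequence of $B$-bimodules
\[ 0\to J^{\otimes_B(s+1)}\to B\otimes_S\overline B^{\otimes_S s}\otimes_SB\to\cdots\to B\otimes_SB\to B\to0 . \]
Tensor it with $\Gamma_1$ on the left and with $\Gamma_{m-1}$ on the right. We get an exact triangle
\[ T\longrightarrow\Gamma_1\otimes_B\Gamma_{m-1}\longrightarrow R=\Gamma_1\otimes_BJ^{\otimes_B(s+1)}\otimes_B\Gamma_{m-1}[s+1], \]
where $T$ has a filtration with quotients $\Gamma_1\otimes_S\overline B^{\otimes_S i}\otimes_S\Gamma_{m-1}[i]$ for $0\le i\le s$.

Let $Q=\Cone(T\to\Gamma_m)$. Since $R$ lies in weights $\ge m+s+1>t$, the complexes $Q$ and $\Cone(\mu_m)$ have the same cohomology in weight $t$. Since $\mu_m$ is a quasi-isomorphism on sheaves, $\widetilde Q\simeq\widetilde R$. By \eqref{eq:pdB} and \eqref{eq:pdGamma},
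\[ \pd T\le2c+mc+2cs\le2ct,\qquad \pd\Gamma_m\le2ct . \]
So $Q$ is finite and $\pd Q\le2ct+1$. By Lemma \ref{lemma:AB}, the map
\begin{equation}\label{eq:inject}
H^j(Q)_t\longrightarrow H^j(\PP,\widetilde R(t))
\end{equation}
is injective for $j<N-2ct$.

To estimate the target, filter each factor $\widetilde J$ by its canonical truncations as a module over $\Os_X\otimes^L_{\Os_\PP}\Os_X$. By Lemma \ref{lemma:sheaf}, the quotients are the complexes $\wedge^a\Nv[a]$ with $1\le a\le c$, on which this algebra acts through $\Os_X$. Hence $\widetilde R$ is a finite iterated extension of complexes of the form
\[ (\Nv[1])^{\otimes m}\otimes\wedge^{a_0}\Nv[a_0]\otimes\cdots\otimes\wedge^{a_s}\Nv[a_s]\,[s+1],\qquad 1\le a_i\le c . \]
We have $m+a_0+\dots+a_s>t$, so Proposition \ref{prop:LP} applies. It shows that $H^j(\PP,\widetilde R(t))=0$ for $j<n-(t+1)c-(s+1)$. Finally $s+1\le t-1$, so
\[ (t+1)c+(s+1)\le2ct-(c-1)(t-1)\le2ct . \]
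Together with \eqref{eq:inject}, this gives $H^j(Q)_t=0$ for $j+2ct<n$.
\end{proof}

\begin{theorem}\label{thm:cotangent}
For every $m\ge1$, the cone $C_m$ of $\LL^{\otimes m}\to\Gamma_m$ has order at least $n-c$.
\end{theorem}

\begin{proof}
Let $\nu=\ord C_1$, so that $2\le\nu\le\infty$. For $m\ge2$ we factor our map as
\[ \LL\otimes_B\LL^{\otimes(m-1)}\to\LL\otimes_B\Gamma_{m-1}\to\Gamma_1\otimes_B\Gamma_{m-1}\to\Gamma_m . \]
The three cones are $\LL\otimes_BC_{m-1}$, $C_1\otimes_B\Gamma_{m-1}$ and $\Cone(\mu_m)$. By Lemma \ref{lemma:order}, Proposition \ref{prop:kunneth} and induction on $m$,
\begin{equation}\label{eq:Cm}
\ord C_m\ge\min(\nu+3,\,n)\qquad\text{for } m\ge2 .
\end{equation}
It remains to show that $\nu\ge n-c$, and we may assume that $\nu$ is finite.

Write $C^+(M)$ for the part of $C(M)$ of positive weight, so that $C^+(\LL)=C_1$. Let $p\ge2$. In weights $\ge p$, the complex $C^+(\Sym^p\LL)$ is a direct summand of $C_p$. In a weight $t$ with $1\le t<p$, its cohomology is that of $\wedge^p\Nv[p](t)$, which lies in degrees $\ge n-c$ by Proposition \ref{prop:LP}. Therefore
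\[ \ord C^+(\Sym^p\LL)\ge\min(\nu+3,\,n). \]
For $p>\max(c,t)$, the complex $C^+(J^p)$ is acyclic in weight $t$ by Lemma \ref{lemma:sheaf}. So \eqref{eq:HKR} shows that $C^+(J^2)$ satisfies the same bound.

On the other hand, by \eqref{eq:pdB} the cohomology of $C(J)$ lies in degrees $\ge N-4c+2=n-3c+2$. Hence $\ord C^+(J)\ge n-c+2$. The triangle $C^+(J^2)\to C^+(J)\to C_1$ now gives
\[ \nu\ge\min(n-c+2,\ \nu+2,\ n-1), \]
and so $\nu\ge n-c$.
\end{proof}

\begin{corollary}\label{cor:odd}
The space $\Sym^{c+1}W$ vanishes in total degrees $\le n-c$. Consequently, the part of $W$ of total degree at most $(n-c)/(c+1)$ is concentrated in odd degrees and has dimension at most $c$.
\end{corollary}

\begin{proof}
The sheaf associated with $\Sym^{c+1}_B\LL$ is $\wedge^{c+1}\Nv[c+1]=0$. Hence $(\Sym^{c+1}_B\LL)[1]$ is a direct summand of $C_{c+1}$, and $\ord\Sym^{c+1}_B\LL>n-c$. By Lemma \ref{lemma:order}, the same bound holds for $\Sym^{c+1}_B\LL\otimes_B\CC=\Sym^{c+1}W$, whose differential is zero. For the second assertion, note that the $(c+1)$-st power of a nonzero even element is nonzero, and so is a product of $c+1$ linearly independent odd elements.
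\end{proof}

\section{Higher normality}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X\subset\PP^N$ be a connected closed submanifold of dimension $n$ and codimension $c\ge2$, and let $k\ge1$. Suppose that
\[ n\ge2c(c+1)k+c . \]
\begin{enumerate}
\item For every $t\le k$, the restriction map $S_t\to H^0(X,\Os_X(t))$ is surjective.
\item There are forms $f_1,\dots,f_s$ of degree at most $k$, with $0\le s\le c$, which generate $I$ in degrees $\le k$ and whose differentials are linearly independent at every point of $X$. They form a regular sequence in $S$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ci}
Under the hypothesis of Theorem \ref{thm:main}, suppose that the hypersurfaces of degree at most $k$ containing $X$ cut out a set of dimension at most $n+1$. Then $X$ is a complete intersection.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first note that forms $f_1,\dots,f_s\in I$ with independent differentials along $X$ are a regular sequence. Indeed, $s\le c$, so every component of their common zero set has dimension at least $n$ and meets $X$. Near $X$ this zero set is smooth of codimension $s$.

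We now make the choices in \S\,\ref{subsec:model} one weight at a time. Let $1\le t\le k$. Suppose that the generators of weight $<t$ and degree $\le0$ are $w_1,\dots,w_s$, that they all have degree $-1$, and that the $f_i=dw_i$ are forms in $I$ with independent differentials along $X$. For $t=1$ there is nothing to assume.

The Koszul algebra $K=S[w_1,\dots,w_s]$ is a sub-dga of $B_{<t}$, and its cohomology is $S/(f_1,\dots,f_s)$ in degree $0$. We have $B_{<t}=K\otimes\Sym W^+$, where $W^+$ is spanned by generators of positive degree. Filter $B_{<t}$ by the weight of the second factor. Since $K_0=\CC$, the quotients are tensor products of complexes $K\otimes(\Sym W^+)_u$. For $u\ge1$ their cohomology lies in degrees $\ge1$. Hence
\[ H^j(B_{<t})=0\quad\text{for } j<0,\qquad H^0(B_{<t})=S/(f_1,\dots,f_s). \]
By \eqref{eq:W} it follows that
\[ W^j_t=0\quad\text{for } j\le-2,\qquad W^{-1}_t=I_t/(f_1,\dots,f_s)_t, \]
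and that the cokernel of $S_t\to H^0(X,\Os_X(t))$ is contained in $W^0_t$.

The space $W^0_t$ has even degree, and its total degree is $2ct\le(n-c)/(c+1)$. By Corollary \ref{cor:odd} it is zero, so $X$ is $t$-normal. We represent a basis of $W^{-1}_t$ by forms in $I_t$ and append them to the list $f_1,\dots,f_s$. The new list generates $I_t$. Applying Lemma \ref{lemma:smooth} below to the new forms one at a time, we see that its differentials are still independent along $X$. This completes the induction.
\end{proof}

\begin{lemma}\label{lemma:smooth}
Assume $n\ge2c(c+1)k+c$. Let $w_1,\dots,w_s\in W^{-1}$ be linearly independent elements of weights $t_1,\dots,t_s\le k$, such that $f_i=dw_i\in I$. If the differentials of $f_1,\dots,f_{s-1}$ are independent along $X$, then so are those of $f_1,\dots,f_s$.
\end{lemma}

\begin{proof}
Put $t=t_s$. By hypothesis, $F=\Nv/\bigoplus_{i<s}\Os_X(-t_i)$ is a vector bundle of rank at most $c$. Let $\sigma\in H^0(X,F(t))$ be the section defined by $f_s$. We claim that
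\begin{equation}\label{eq:hc}
h^c\cup\sigma\ne0\quad\text{in } H^c(X,\Omega^c_X\otimes F(t)).
\end{equation}
This implies the lemma. Indeed, if $\sigma$ has a zero, then its zero set has an irreducible component $Z$ of codimension $b\le c$ in $X$. The product of $\sigma$ with the current of integration over $Z$ is zero. By Barth's theorem, this current represents a nonzero multiple of $h^b$. So $h^b\cup\sigma=0$, contrary to \eqref{eq:hc}.

To prove \eqref{eq:hc}, we extend both factors across the vertex. The $\delta w_i$ are cocycles, and
\[ \LL'=\LL\Big/\bigoplus_{i<s}B\,\delta w_i \]
is a semi-free module. By Lemma \ref{lemma:sheaf}, its associated sheaf is $F[1]$, and $\delta w_s$ corresponds to $\sigma$.

Next let $\iota\colon\Omega_{B/\CC}\to B$ be the contraction with the derivation that multiplies each element by its weight, and let $\Theta=\Cone(\iota)$. The exact sequence
\begin{equation}\label{eq:euler}
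0\to V\otimes B(-1)\to\Omega_{B/\CC}\to\LL\to0
\end{equation}
identifies the sheaf of $\Omega_{B/\CC}$ with $(V\otimes\Os_X(-1))/\Nv$. This is the Euler extension of $\Os_X$ by $\Omega_X$, whose class is $h$ up to a nonzero constant. So $\widetilde\Theta\simeq\Omega_X[1]$, and the image $u\in\Theta$ of $1\in B$ corresponds to that class.

Consider $M=\Sym^c_B\Theta\otimes_B\LL'$ and its cocycle $z=u^c\otimes\delta w_s$, which has degree $-1$ and weight $t$. Projection to weight zero is a map of dg $B$-modules $\Theta\to\CC$ sending $u$ to $1$. Together with $\LL'\to\LL'\otimes_B\CC$, it gives a map of complexes
\[ M\to W/\langle w_1,\dots,w_{s-1}\rangle \]
sending $z$ to $w_s$. Hence $z$ is not a boundary. Its image in
\[ H^{-1}(LM)_t=H^c(X,\Omega_X^c\otimes F(t)) \]
is a nonzero multiple of $h^c\cup\sigma$. It therefore suffices to show that $H^{-2}(C(M))_t=0$.

By \eqref{eq:euler}, $\Theta$ is an iterated extension of $B$, copies of $B(-1)[1]$, and $\LL[1]$. Similarly, $\LL'$ is an iterated extension of $\LL$ and the modules $B(-t_i)[2]$. Thus $M$ is a direct summand of a finite iterated extension of modules
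\[ \LL^{\otimes m}(-i)[b],\qquad 0\le m\le c+1,\quad i\ge0,\quad 0\le b\le c+2 . \]
In a weight $t'\le k$, the cohomology of $C(\LL^{\otimes m})$ lies in degrees
\[
\begin{array}{ll}
\ge n-c+1 & \text{if } m=0,\text{ by \eqref{eq:pdB}},\\[2pt]
\ge n-mc & \text{if } m\ge1 \text{ and } t'<m,\text{ by Proposition \ref{prop:LP}},\\[2pt]
\ge n-c-2ck & \text{if } m\ge1 \text{ and } t'\ge m,\text{ by Theorem \ref{thm:cotangent}}.
\end{array}
\]
So the cohomology of $C(M)_t$ lies in degrees $\ge n-2c-2-\max(c^2,2ck)$. This number is nonnegative, because $n\ge2c^2+2ck+c$ and $c\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ci}]
Let $Y$ be the complete intersection defined by $f_1,\dots,f_s$. By hypothesis $s\ge c-1$. The scheme $Y$ is smooth along $X$, and each of its components meets $X$. If $s=c$, it follows that $Y=X$. If $s=c-1$, then $X$ is a Cartier divisor on $Y$. Since $\dim Y\ge3$, the Picard group of $Y$ is generated by $\Os_Y(1)$ (Exp.~XII, Cor.~3.7, \cite{SGA2}), and every section of $\Os_Y(t)$ is the restriction of a form. So $X$ is cut out in $Y$ by one more equation.
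\end{proof}

\begin{remark}
Corollary \ref{cor:odd} allows up to $c$ generators of odd degree in low total degree. Those of degree $-1$ are the equations $f_i$. We do not know how to exclude generators of degree $1,3,5,\dots$ in general. This is why Theorem \ref{thm:main} asserts no vanishing of $H^j(\Is_X(t))$ for $j\ge2$.
\end{remark}

\section{The Atiyah class and higher cohomology}\label{sec:atiyah}

In this section we show that, in a large range, the cohomology of $\Is_X(t)$ can first become nonzero only at special values of $t$, which are determined by the Chern classes of $X$. In codimension two these values can be excluded.

\begin{lemma}\label{lemma:CH}
Let $F$ be a holomorphic vector bundle of rank $r$ on a complex manifold $Y$. Then the class $c_r(F)\in H^r(Y,\Omega_Y^r)$ annihilates $H^q(Y,\Omega^p_Y\otimes F)$ for all $p$ and $q$.
\end{lemma}

\begin{proof}
Choose a smooth $(1,0)$-connection $\nabla$ on $F$. The $\dbar$-closed form $R=[\dbar,\nabla]\in\mathcal A^{1,1}(\operatorname{End}F)$ represents the Atiyah class, and $\det R$ represents $c_r(F)$ up to a nonzero constant. The entries of $R$ commute. By the Cayley--Hamilton identity, $\det R\cdot\mathrm{Id}=R'R$, where $R'$ is a polynomial in $R$ and the forms $\operatorname{tr}R^i$. In particular $\dbar R'=0$. For a $\dbar$-closed $F$-valued form $\xi$ we have $R\xi=\dbar\nabla\xi$, and so $\det R\wedge\xi=\dbar(R'\nabla\xi)$.
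\end{proof}

\begin{lemma}\label{lemma:step}
Let $\mathcal F$ be a coherent sheaf on $\PP$, and suppose that the map
\[ h^r\colon H^j(\mathcal F(t))\to H^{j+r}(\Omega^r_\PP\otimes\mathcal F(t)) \]
is zero. If $H^{j+a}(\mathcal F(t-a-1))=0$ for $0\le a<r$, then $H^j(\mathcal F(t))=0$.
\end{lemma}

\begin{proof}
Tensor the exact sequence
\[ 0\to\Omega^{a+1}_\PP\to\wedge^{a+1}V\otimes\Os(-a-1)\to\Omega^a_\PP\to0 \]
with $\mathcal F(t)$. Up to a nonzero constant, the connecting homomorphism is the product with $h$. By hypothesis it is injective on $H^{j+a}(\Omega_\PP^a\otimes\mathcal F(t))$ for $0\le a<r$. So $h^r$ is injective on $H^j(\mathcal F(t))$.
\end{proof}

\begin{theorem}\label{thm:codim2}
Let $X\subset\PP^N$, $N\ge4$, be a connected closed submanifold of codimension two. If $N\le5$, assume that $\omega_X$ is a power of $\Os_X(1)$. If $X$ is not a complete intersection, then
\[ H^j(\PP^N,\Is_X(t))=0\qquad\text{for } j\ge0,\quad t\ge0,\quad j+\lfloor t/2\rfloor\le N-3 . \]
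In particular, $X$ is always $t$-normal for $t\le2N-7$, and it is a complete intersection if it lies on a hypersurface of degree at most $2N-5$.
\end{theorem}

\begin{corollary}\label{cor:PV}
The vanishing \eqref{eq:PV} holds for all submanifolds of codimension two.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:codim2}]
For $N\ge6$ the Picard group of $X$ is generated by $\Os_X(1)$ (\cite{Larsen}). So in all cases $\det\mathcal N=\Os_X(e)$ for some $e>0$. Serre's construction gives a vector bundle $F$ of rank two on $\PP$ and an exact sequence
\[ 0\to\Os(-e)\to F\to\Is_X\to0 . \]
We have $c_2(F(t))=P(t)h^2$, where $P(t)=t^2-et+\deg X$. Let $t_0$ be the smallest integer root of $P$, or $\infty$ if there is none. Then $t_0\ge1$. We claim that
\begin{equation}\label{eq:region}
H^j(F(t))=0\qquad\text{for } -2\le t<t_0,\quad 0\le j\le N-3-\lfloor t/2\rfloor .
\end{equation}
For $t<0$, Kodaira's theorem on $X$ gives $H^j(F(t))=0$ for all $j\le N-2$. Let $0\le t<t_0$. Then $P(t)\ne0$, so $h^2$ annihilates $H^j(F(t))$ by Lemma \ref{lemma:CH}. If $(j,t)$ lies in the region \eqref{eq:region}, then so do $(j,t-1)$ and $(j+1,t-2)$. The claim follows from Lemma \ref{lemma:step} by induction on $t$.

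The map $H^j(F(t))\to H^j(\Is_X(t))$ is surjective for $j\le N-2$. So the theorem follows from \eqref{eq:region} if $t_0>2N-5$. Suppose instead that $t_0\le2N-5$, and let $t_1=e-t_0\ge t_0$ be the other root of $P$. Let $m$ be the least integer with $H^0(F(m))\ne0$. By \eqref{eq:region}, $m\ge t_0$.

A stable bundle of rank two on projective space satisfies $c_1^2-4c_2<0$ (\cite{Barth2}, \cite{OSS}). For $F$ this number is $(t_1-t_0)^2\ge0$. So $F$ is not stable, which means that $m\le e/2$. Thus $t_0\le m\le t_1$, and $P(m)\le0$. By the minimality of $m$, the zero scheme of a nonzero section of $F(m)$ is either empty or of codimension two and degree $P(m)$. It is therefore empty, and $F$ is an extension of line bundles. Such an extension splits on $\PP^N$, so $X$ is a complete intersection, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PV}]
The assertion is that $H^j(\Is_X(k))=0$ for $j\ge1$, $k\ge0$ and $j+k\le N-3$. It holds for complete intersections, so for $N\ge6$ it follows from Theorem \ref{thm:codim2}. For $N\le5$ the only cases are the connectedness of $X$ and, for a threefold in $\PP^5$, the vanishing \eqref{eq:barth} of $H^1(\Os_X)$ and Zak's theorem on linear normality.
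\end{proof}

\begin{remark}
Ran proved that $X$ is a complete intersection if it lies on a hypersurface of degree at most $N-2$ (\cite{Ran1}). The bound $2N-7$ for normality is attained when $N=4$. Indeed, an abelian surface of degree $10$ in $\PP^4$ (\cite{HM}) has $h^0(\Os_X(2))=20>15$, so it is not $2$-normal.
\end{remark}

In higher codimension no bundle on $\PP$ is available, but Lemma \ref{lemma:CH} can be applied on $X$ to the cohomology sheaves $\wedge^a\Nv$ of the derived self-intersection. If $n\ge3c$, then by Barth's theorem there are complex numbers $d_1,\dots,d_c$ such that
\[ c(\mathcal N)=(1+d_1h)\cdots(1+d_ch). \]
For a complete intersection they are the degrees of the equations.

\begin{theorem}\label{thm:roots}
Let $n\ge3c$. Suppose that no sum $\sum_{i\in\Sigma}d_i$ with $\Sigma\subset\{1,\dots,c\}$ belongs to $\{1,\dots,k\}$. Then
\[ H^j(\PP^N,\Is_X(t))=0\qquad\text{for } j\ge0,\quad 1\le t\le k,\quad j+t\le n+1-2^c . \]
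\end{theorem}

\begin{proof}
Let $1\le t\le k$ and $0\le a\le c$. The top Chern class of $\wedge^a\Nv(t)$ is
\[ \prod_{|\Sigma|=a}\Bigl(t-\sum_{i\in\Sigma}d_i\Bigr)\cdot h^{\binom ca}, \]
and the coefficient is nonzero by hypothesis. By Lemma \ref{lemma:CH}, $h^{\binom ca}$ annihilates $H^\bullet(X,\Omega_X^\bullet\otimes\wedge^a\Nv(t))$.

The algebra $\Omega^\bullet_\PP|_X$ has a filtration by ideals with quotients $\Omega_X^{\bullet-a}\otimes\wedge^a\Nv$, for $0\le a\le c$. Hence $h^{2^c}$ annihilates $H^\bullet(\Omega^\bullet_\PP\otimes\Os_X(t))$. By Lemma \ref{lemma:CH} again, $h$ annihilates $H^\bullet(\Omega^\bullet_\PP(t))$. It follows that $h^{2^c+1}$ annihilates $H^\bullet(\Omega^\bullet_\PP\otimes\Is_X(t))$.

By Lemma \ref{lemma:step}, it now suffices to show that $H^{j+a}(\Is_X(t-a-1))=0$ for $0\le a\le2^c$. If $t-a-1\ge1$, this holds by induction on $t$. If $t-a-1=0$, then $j+a=j+t-1\le n-c$, and it follows from \eqref{eq:barth} and the connectedness of $X$. If $t-a-1<0$, then $j+a\le n$, and it follows from Kodaira's theorem.
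\end{proof}

\end{document}
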